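# Ergodicity on random regular graphs up to exponentially rare samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Anderson model on a random regular graph with $N$ sites, any fixed connectivity $d\ge3$, and bounded diagonal disorder of any strength. At every energy of the delocalized phase we prove that a window of width $2s/N$ contains its full share of levels, with extended wave functions, except with probability $\exp[-c\min(s\ln s,N)]$. The bound holds for all large $s$, from the level spacing up to a small macroscopic scale. In particular, opening a gap has a cost proportional to $N$, with a coefficient that stays positive as the width tends to zero. This order is optimal. The largest level spacing is $O(\ln N/(N\ln\ln N))$, parametrically below its Poisson value.

***Introduction.*** The Anderson transition [1] on a tree is governed by a closed recursion for Green functions [2]. A random regular graph (RRG) is a finite counterpart of the tree without a boundary. The supersymmetric theory of sparse matrices [3] predicts that its delocalized phase is ergodic, with Wigner–Dyson level statistics and an inverse participation ratio (IPR) of order $1/N$. Numerical studies [4] suggested instead a non-ergodic delocalized regime, possibly with Poisson statistics. Tikhonov, Mirlin and Skvortsov [5] explained these observations as a finite-size crossover and gave numerical evidence for ergodicity above a correlation volume $N_c$. The analytical theory was developed in Ref. [6]. Fluctuations of the number of levels in a fixed interval were computed with replicas in Ref. [7].

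Rigorous results cover parts of this picture. Extended states on the tree are known at weak disorder and under resonance criteria [8]. Quantum ergodicity on tree-like expanders is known at weak disorder [9], and a mobility edge on RRG at large degree [10]. For the clean graph there are local laws with polynomially small failure probability [11] and, recently, bulk universality [12]. Gaussian orthogonal ensemble (GOE) statistics have also been obtained for sufficiently weak disorder inside the clean band [13].

Here we ask how unlikely it is that a sample fails to be ergodic. We prove bounds that are stronger than those for independent levels on every scale. They hold in the whole delocalized phase, with no assumption of weak disorder or large degree. To our knowledge, such bounds have not been obtained at fixed degree for any disorder strength.

Rare samples can have strong correlations between different branches, so the usual distributional equation cannot be applied to them. Our two main steps replace it. We show that the metallic solution on the tree is stable against arbitrarily correlated competitors. We also show that making loops important has an entropy cost of order $s\ln s$.

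***Model.*** Let $A$ be the adjacency matrix of a uniformly random simple $d$-regular graph on $N$ vertices, with $d=K+1\ge3$. We consider
$$H=-A+V,\qquad G(z)=(H-z)^{-1}.$$
The $V_x$ are independent of each other and of the graph. They have a common bounded density $\nu$ with bounded support. The model of Ref. [5] has $d=3$ and $\nu$ uniform on $[-W/2,W/2]$. We write $E_n,\psi_n$ for the eigenvalues and normalized eigenvectors, and $\mathbb H$ for the open upper half-plane.

On the infinite $d$-regular tree, the *children* of a directed edge $e=(x\to y)$ are the $K$ edges $f=(y\to u)$ with $u\ne x$. The Green function $\Gamma_e(z)$ at $y$, with $x$ removed, satisfies
$$\Gamma_e=\frac1{V_y-z-\sum_{f}\Gamma_f}.\tag{1}$$
We call $E$ **metallic** if $\operatorname{Im}\Gamma_e(E+i\eta)$ does not tend to zero in probability as $\eta\downarrow0$. This is the standard definition of the delocalized phase [2,8]. For the model of Ref. [5] at $E=0$, numerical solution of (1) identifies it with $W<W_c\approx18.17$ [6]. We do not use the location of the transition.

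Throughout, $\Omega=\min(s\ln s,N)$. Constants may depend on $d,\nu,E,\varepsilon$, but not on $s$ or $N$.

**Theorem 1.** *Let $E$ be metallic. Then all nearby energies are metallic, and the tree Green function at a vertex $o$ converges in probability, as $z\to E$ in $\mathbb H$, to a limit $\mathcal G\in\mathbb H$.*

*For every $\varepsilon>0$ there are $\eta_0,c,s_0>0$ with the following property. Let $z_0=E+i\eta_0$ and $z=E'+is/N$, where $|E'-E|\le\eta_0$ and $s_0\le s\le\eta_0N$. Outside an event of probability $e^{-c\Omega}$,*
$$\frac1N\sum_x\min\{1,|G_{xx}(z)-G_{xx}(z_0)|\}\le\varepsilon,\tag{2}$$
*and the empirical law of $(V_x,G_{xx}(z_0))$ is within $\varepsilon$ of the law of $(V_o,\mathcal G)$ in the bounded-Lipschitz metric. One can take $\eta_0\le\varepsilon$.*

The limit has the form $\mathcal G=1/(V_o-E-\Sigma)$, with $\Sigma\in\mathbb H$ independent of $V_o$. Hence the density of states $\rho=\mathbb E\operatorname{Im}\mathcal G/\pi$ lies in $(0,\|\nu\|_\infty]$. We first derive the consequences of Theorem 1 and then prove it.

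***Level statistics.*** Let $I=[E'-s/N,E'+s/N]$, and let $\mathcal N(I)$ be the number of levels in $I$.

**Theorem 2.** *(a) For metallic $E$ and $\varepsilon>0$ there are $\eta_0,c,s_0>0$ such that, for $|E'-E|\le\eta_0$ and $s_0\le s\le\eta_0N/2$,*
$$\mathbb P\{\mathcal N(I)<(1-\varepsilon)\,2\rho s\}\le e^{-c\Omega}.$$
*(b) Let $J$ be a compact interval of metallic energies. There are $c,s_0>0$ such that, for all large $N$, all $E'\in J$ and all $s\ge s_0$,*
$$\mathbb P\{\mathcal N(I)=0\}\le \exp[-c\min(s\ln s,N)].\tag{3}$$
*With probability at least $1-1/N$, no subinterval of $J$ longer than $C\ln N/(N\ln\ln N)$ is free of levels.*

*Proof.* We use the following fact. Given $a_*,\tau>0$, there are a finite set $F\subset[1,2]$ and $\tau'\in(0,1)$ such that, for every positive measure $\mu$ and every $a\in[0,a_*]$,
$$\max_{v\in F}\Big|\int\frac{v\,\mu(du)}{u^2+v^2}-a\Big|\le\tau'\quad\Longrightarrow\quad\Big|\mu([-1,1])-\frac{2a}\pi\Big|\le\tau.\tag{4}$$
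If this failed, let $F$ increase to a dense set, let $\tau'\to0$, and take a limit of the measures $\mu(du)/(1+u^2)$ on the compactified line. The limit satisfies $\int\mu(du)/(u^2+v^2)=a/v$ on $[1,2]$, hence for all $v>0$ by analyticity. No mass escapes to infinity, since $a/v\to0$. By uniqueness of the Stieltjes transform in $u^2$, the even part of the limit is $(a/\pi)\,du$, a contradiction.

Put $\omega=s/N$ and
$$\mu_x=\omega^{-1}\sum_n|\psi_n(x)|^2\,\delta_{(E_n-E')/\omega}.$$
For $\mu=\mu_x$, the integral in (4) equals $\operatorname{Im}G_{xx}(E'+iv\omega)$. Call $x$ *good* if $a_x=\operatorname{Im}G_{xx}(z_0)\le a_*$ and the hypothesis of (4) holds with $a=a_x$. At a good site,
$$\Big|\sum_{E_n\in I}|\psi_n(x)|^2-\frac{2a_x\omega}{\pi}\Big|\le\tau\omega.\tag{5}$$
Choose $a_*$ large and $\tau<1$ small. Then apply Theorem 1 at the points $E'+iv\omega$, $v\in F$, with an accuracy $\varepsilon'$ chosen last. At most a fraction $|F|\varepsilon'/\tau'$ of sites violate the hypothesis of (4). The average of $a_x\mathbf 1\{a_x\le a_*\}$ is as close to $\pi\rho$ as we wish. Thus, outside an event of probability $e^{-c\Omega}$,
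$$\sum_{x\ \mathrm{good}}\ \sum_{E_n\in I}|\psi_n(x)|^2\ge(1-\varepsilon)\,2\rho s.\tag{6}$$
This proves (a).

For (b), cover $J$ by finitely many of the neighborhoods in (a). Larger $s$ are covered because the probability of an empty window decreases with its width. The last claim follows from a union bound over a grid of $O(N)$ energies, with $s=C'\ln N/\ln\ln N$. ∎

Independent levels would leave a window of half-width $\omega$ empty with probability $e^{-2\rho\omega N}$, and their largest spacing would be of order $\ln N/N$. In contrast, (3) gives $e^{-cN}$ for all $\omega\ge1/\ln N$, with $c$ independent of $\omega$.

The order $N$ cannot be improved. If $p=\mathbb P\{|V_x-E'|>d+\omega\}$ is positive, the window is empty with probability at least $p^N$, because $\|A\|\le d$. In the model of Ref. [5] this applies to every $W>6+2\omega$. The gap probability is therefore $e^{-\Theta(N)}$ at all metallic energies in this range of disorder, which includes the regime near the transition.

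***Eigenfunction statistics.*** For a level in $I$, define the weight carried by small amplitudes,
$$w_n=\sum_x|\psi_n(x)|^2\,\mathbf 1\{|\psi_n(x)|^2\le Cs/N\}.$$

**Theorem 3.** *In the setting of Theorem 2(a), the constants can be chosen, together with $C$, so that*
$$\mathbb P\Big\{\sum_{E_n\in I}w_n<(1-\varepsilon)\,2\rho s\Big\}\le e^{-c\Omega},\qquad \mathbb E\sum_{E_n\in I}(1-w_n)\le6\varepsilon\rho s.\tag{7}$$

*Proof.* By (5), $|\psi_n(x)|^2\le(a_*+1)s/N$ at every good site. The first bound is therefore (6), with $C=a_*+1$.

For the second, the quantity $V_x-1/G_{xx}(z)$ does not depend on $V_x$. Hence
$$\mathbb E\operatorname{Im}G_{xx}(z)=\mathbb E\,\Phi\big(V_x-1/G_{xx}(z)\big),\qquad \Phi(\zeta)=\int\operatorname{Im}\frac{\nu(v)\,dv}{v-\zeta}.$$
The function $\Phi$ is bounded and continuous on $\mathbb H$. By Theorem 1, this expectation can be made arbitrarily close to $\mathbb E\Phi(E+\Sigma)=\pi\rho$. Applying (4) to $\mathbb E\mu_x$ gives $\mathbb E\mathcal N(I)\le(1+\varepsilon)2\rho s$. Subtracting the first bound, with $s_0$ large, proves the claim. ∎

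At fixed $s=s_0$, all but a fraction $O(\varepsilon)$ of the weight lies on amplitudes $|\psi|^2=O(1/N)$. That part of each state contributes $O(1/N)$ to its IPR, so the states occupy a finite fraction of the graph.

At $s=N^{1-D}$ with $0<D<1$, Eq. (7) bounds the probability of fractal behavior. Failing to place the expected weight on amplitudes $O(N^{-D})$ has probability at most $\exp(-c'N^{1-D}\ln N)$.

***Stability on the tree.*** We now prove Theorem 1. Averaging (1) over $V_y$ gives $\mathbb P\{|\Gamma_e|>t\}\le2\|\nu\|_\infty/t$. We can thus choose $\eta_j\downarrow0$ such that the field $(V,\Gamma(E+i\eta_j))$ converges in law to a field $(V,\Gamma)$ with $\mathbb P\{\operatorname{Im}\Gamma_e>0\}>0$. We call this the *reference field*.

It obeys (1) at $z=E$. Its values on edges pointing into disjoint branches are independent of each other and of the potentials outside those branches. Since $\Gamma_e$ is real exactly when all its children are real, the probability $p<1$ of this event satisfies $p=p^K$. So $\Gamma_e\in\mathbb H$ almost surely.

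We consider random fields whose law is invariant under automorphisms of the tree. The *density* of an invariant set of vertices or directed edges is the probability that a given one belongs to it. We use the mass-transport principle [16]: under any equivariant rule for sending nonnegative mass, the mean mass sent equals the mean mass received.

Put $\alpha_0=(ed)^{-2}$ and $C_0=6+2\ln d$. An invariant field $(V,\Gamma,\tilde\Gamma)$ is *admissible* if $(V,\Gamma)$ is the reference field, $\tilde\Gamma_e$ lies in the closure of $\mathbb H$ in the Riemann sphere, and two conditions hold.

- **(A)** $\tilde\Gamma$ obeys (1) at $z=E$ on every edge that has at most one child with $\tilde\Gamma=\infty$.
- **(B)** Every vertex set $U$ that is a measurable equivariant function of the field, with density $\alpha\in(0,\alpha_0)$, satisfies
$$\mathbb E\big[(\deg_Uo-2)\mathbf 1_{o\in U}\big]\le 2C_0\,\alpha/\ln(1/\alpha).$$

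Here $\deg_U o$ is the number of neighbors of $o$ in $U$. No independence is assumed for $\tilde\Gamma$.

As in Ref. [14], we compare solutions through the hyperbolic distance:
$$\gamma(\zeta,\zeta')=\frac{|\zeta-\zeta'|^2}{\operatorname{Im}\zeta\operatorname{Im}\zeta'}=2\cosh\operatorname{dist}(\zeta,\zeta')-2 .$$
Let $\gamma_e=\gamma(\Gamma_e,\tilde\Gamma_e)$, with $\gamma_e=\infty$ if $\tilde\Gamma_e\notin\mathbb H$.

**Proposition 1.** *There is $r>0$, depending only on the reference field, such that every admissible field with $\mathbb P\{\gamma_e>1\}\le r$ has $\tilde\Gamma=\Gamma$ almost surely.*

*Proof. Step 1: a maximum principle.* Write $a_f=\operatorname{Im}\Gamma_f$, $\tilde a_f=\operatorname{Im}\tilde\Gamma_f$ and $\Delta_f=\tilde\Gamma_f-\Gamma_f$. The map $\zeta\mapsto1/(V_y-E-\zeta)$ is an isometry of $\mathbb H$. If all children of $e$ have finite $\gamma$, Cauchy–Schwarz gives
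$$\gamma_e=\frac{|\sum_f\Delta_f|^2}{\sum_fa_f\sum_f\tilde a_f}\le\sum_fp_{ef}\gamma_f,\qquad p_{ef}=\frac{a_f}{\sum_{f'}a_{f'}}.\tag{8}$$
Equality holds only if $\Delta_f/\tilde a_f$ is the same for all children.

Let $\sigma e$ be the child with the largest $\gamma$, with ties broken by the values of $V$. In all cases $\gamma_{\sigma e}\ge\gamma_e$. So the set $Q_t=\{e:\gamma_e>t\}$ contains the whole *orbit* $e,\sigma e,\sigma^2e,\dots$ of each of its members.

*Step 2: two absorbing side branches bound $\gamma$.* Put $h(\zeta)=\operatorname{Im}\zeta/(1+|\zeta|^2)$, so that $1/h(\zeta)=2+\gamma(\zeta,i)$. The triangle inequality gives
$$2+\gamma(\zeta_1,\zeta_3)\le[2+\gamma(\zeta_1,\zeta_2)]\,[2+\gamma(\zeta_2,\zeta_3)].\tag{9}$$
Call a step from $e$ to a child $f$ *firm* if all siblings of $f$ have $h(\Gamma)\ge1/L$. The constant $L$ is fixed below. We claim that there is $\Lambda=\Lambda(L)\ge2$ with the following property for $t\ge1$:

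> If the steps $e\to f\to g$ are firm and all siblings of $f$ and $g$ have $\gamma\le t$, then $\gamma_e\le\Lambda t$.

Let $\zeta$ denote either $\Gamma$ or $\tilde\Gamma$, and suppose $h(\zeta)\ge\kappa$ on all these siblings. Whatever the value of $\zeta_g$, including $\infty$, Eq. (1) shows that $\zeta_f$ is finite and $\operatorname{Im}\zeta_f\ge\kappa|\zeta_f|^2$. The sum $\xi$ over the children of $e$ then obeys $\operatorname{Im}\xi\ge\kappa(1+|\xi|^2/K)$. Since $V$ is bounded, $h(\zeta_e)\ge c\kappa$.

For $\Gamma$ we may take $\kappa=1/L$. For $\tilde\Gamma$, Eq. (9) allows $\kappa=1/(3Lt)$. A second use of (9) gives $\gamma_e\le3L^2t/c^2$, as claimed.

*Step 3: $\gamma$ is integrable.* Along a fixed path, different steps are firm independently. Each fails with a probability $\theta$ that tends to zero as $L\to\infty$.

Call $e$ *$\ell$-exceptional* if some path of $\ell+3$ successive children starting from $e$ has more than $\ell/8$ non-firm steps. This has probability at most $(2K)^{\ell+3}\theta^{\ell/8}\le e^{-b\ell}$, where $b$ can be made as large as we wish by the choice of $L$.

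Call $e$ *marked* if the first four steps of its orbit are firm. If $e$ is not $\ell$-exceptional, at least half of $e,\dots,\sigma^{\ell-1}e$ are marked. Let $m(t)\le r$ be the density of marked edges in $Q_t$. Fix $t\ge1$, put $m=m(t)$ and $m'=m(\Lambda t)$, and suppose $m'>0$.

Let $e_0\in Q_{\Lambda t}$ be marked, with orbit $e_0,e_1,\dots$. By Step 2, $Q_t$ contains a sibling $f$ of $e_1$ or $e_2$, and a sibling $f'$ of $e_3$ or $e_4$. Ties are again broken by $V$. Declare three edges to be *seeds*: $f$, $f'$, and the edge $e_1$ or $e_2$ of which $f$ is a sibling. Their orbits form a two-sided infinite path with a third ray attached.

Let $Z\subset Q_t$ be the union of the orbits of all seeds, and let $\beta\le r$ be its density. Its vertex set $U$ has density at most $d\beta$. Every vertex of $U$ has degree at least two in $U$. Each marked edge of $Q_{\Lambda t}$ has a vertex of degree at least three within distance four. For $r<\alpha_0/d$, mass transport and (B) give
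$$m'\le C_1\,\beta/\ln(1/d\beta),\tag{10}$$
where $C_1$ depends only on $d$. We now fix $L$ so that $b=\max(48C_1,\ln K)$ is allowed.

Next we bound $\beta$. For $e\in Z$, let $n(e)$ be its number of $\sigma$-preimages in $Z$. Call $e$ a *merger* if $n(e)\ge2$. By mass transport, $n$ has mean one on $Z$. Edges with $n=0$ are seeds, and seeds have density at most $3m'$. Since $n\le2(n-1)$ at a merger, preimages of mergers have density at most $6m'$.

Following unique preimages backwards, we see that the edges of $Z$ that reach a merger in $1,\dots,\ell$ steps have density at most $6\ell m'$. On the remaining edges, each of $\sigma,\dots,\sigma^\ell$ is injective. Let each remaining non-exceptional edge $e$ send unit mass to every marked edge among $e,\dots,\sigma^{\ell-1}e$. It sends at least $\ell/2$, and a marked edge receives at most $\ell$. Therefore
$$\beta\le2m+6\ell m'+e^{-b\ell}.$$
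The choice $\ell=\lceil b^{-1}\ln(1/m')\rceil$ gives
$$\beta\le2m+m'\big[7+6b^{-1}\ln(1/m')\big].$$

Suppose $\beta>4m$. Then $\beta\le m'[14+12b^{-1}\ln(1/m')]$, so $d\beta\le\sqrt{m'}$ for small $r$. Eq. (10) would give
$$m'\le m'\Big[\frac{28C_1}{\ln(1/r)}+\frac12\Big],$$
which is false for small $r$. Hence $\beta\le4m$, and
$$m(\Lambda t)\le\frac{4C_1}{\ln(1/dr)}\,m(t)\le\Lambda^{-4}m(t)$$
once $r$ is small enough. This inequality is trivial if $m'=0$.

Thus $m(\Lambda^n)\le\Lambda^{-4n}$. A non-exceptional edge of $Q_t$ has a marked member of $Q_t$ among its descendants of generation less than $\ell$, itself included. So
$$\mathbb P\{\gamma_e>t\}\le K^\ell m(t)+K^{-\ell}.$$
With $t=\Lambda^n$ and $\ell=\lceil2n\ln\Lambda/\ln K\rceil$, this is at most $(K+1)\Lambda^{-2n}$. It follows that $\mathbb E\gamma_e<\infty$.

*Step 4: equality in (8).* We use the stationary weights of the non-backtracking walk that appear in Ref. [9]. For $e=(x\to y)$, let $\bar e=(y\to x)$ and $\mathcal G_y=(1/\Gamma_e-\Gamma_{\bar e})^{-1}$. By (1), $\mathcal G_y$ does not depend on $x$. Set
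$$T_e=\frac{a_ea_{\bar e}}{|1-\Gamma_e\Gamma_{\bar e}|^2}=|\mathcal G_y|^2a_{\bar e}\sum_fa_f .$$
The first form shows that $0<T_e=T_{\bar e}\le1/4$. The second gives $T_ep_{ef}=|\mathcal G_y|^2a_{\bar e}a_f$. Summing over the parents $e$ of $f$ yields $\sum_eT_ep_{ef}=T_f$. By mass transport,
$$\mathbb E\Big[T_e\sum_fp_{ef}\gamma_f\Big]=\mathbb E[T_e\gamma_e]<\infty .$$
So (8) is almost surely an equality.

Since $d\ge3$, any two edges leaving a vertex $y$ are siblings. Thus $\Delta_f/\tilde a_f$ has a common value $u$ on all of them. The ratio
$$\frac{\tilde\Gamma_f-\Gamma_f}{\tilde\Gamma_f-\overline{\Gamma_f}}=\frac{u}{u+2i(1-\operatorname{Im}u)}$$
then also has a common value, which we call $\chi_y$. Eq. (1) gives
$$\chi_x=(\Gamma_e/\overline{\Gamma_e})\,\chi_y,\qquad \chi_y=(\Gamma_{\bar e}/\overline{\Gamma_{\bar e}})\,\chi_x .$$
If $\chi_x\neq0$, then $\Gamma_e\Gamma_{\bar e}$ is real. Given $\Gamma_{\bar e}$ and the values on the children of $e$, this happens for exactly one value of $V_y$, so it has probability zero. Hence $\chi=0$ and $\tilde\Gamma=\Gamma$. ∎

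***Loops.*** We work in the pairing model, where the $dN$ half-edges are matched uniformly. Conditioned on being simple, it gives the RRG. The probability of that condition tends to $e^{-(d^2-1)/4}$ [18], so upper bounds transfer up to a constant factor.

For a vertex set $X$, call a half-edge outside $X$ a *port* if it is matched into $X$. Let $\Xi$ be the vertex–port incidence matrix and $H^X$ the Hamiltonian with $X$ deleted. We attach an absorbing lead, that is, a potential $-i$, at each port. The scattering matrix is
$$S^X=1+2i\,\Xi^T(H^X-i\Xi\Xi^T-z)^{-1}\Xi=\frac{1+iM}{1-iM},\qquad M=\Xi^T(H^X-z)^{-1}\Xi .$$
Since $\operatorname{Im}M\ge0$, we have $\|S^X\|\le1$. A principal block of $S^X$ is the same Cayley transform of the Green matrix on those ports, computed with leads kept on the other ports.

For $e=(x\to y)$, define $g_e(z)$ by $S^{x}_{ee}=(i-g_e)/(i+g_e)$. For a self-loop put $g_e=i$. Thus $g_e$ is the Green function at $y$ with $x$ deleted and leads on the other ports. It maps $\mathbb H$ holomorphically into $\mathbb H$.

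Call $y$ *$\delta$-loopy at $z$* if its ball $B(y)$ of radius two is a tree and, for some neighbor $x$ and neighbors $u,u'\ne x$ (possibly $u=u'$),
$$|S^y_{ux}|>\delta\qquad\text{or}\qquad|S^{\{x,y\}}_{uu'}-S^y_{uu'}|>\delta .$$

**Proposition 2.** *For $\delta\in(0,1)$ there are $c_\delta,s_\delta>0$ such that, whenever $s=N\operatorname{Im}z\in[s_\delta,N]$,*
$$\mathbb P\{\text{at least }\delta N\text{ vertices are }\delta\text{-loopy at }z\}\le e^{-c_\delta s\ln s}.$$

*Proof.* Choose independently a uniform set $Y$ of $k=\lfloor c_1\delta^2s\rfloor$ vertices, where $c_1=c_1(d)$ is small. Call two distinct ports $u,x$ of $Y$ *linked* if either of the following holds.

- $|S^Y_{ux}|>\delta/2$.
- Row $u$ of $S^{Y\cup x}-S^Y$ has norm larger than $\delta/2$. Here $x$ also denotes the vertex carrying the port, and only ports of $Y$ away from that vertex are kept.

The difference $S^{Y\cup x}-S^Y$ has rank at most $d+1$ and norm at most $2$. Together with $\|S^Y\|\le1$, this shows that every sample has at most $Ck/\delta^2$ linked pairs. In this proof $C$ depends only on $d$.

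*Linked ports rarely meet at one vertex.* Condition on $Y$, on $V$, and on the pairs of half-edges lying entirely outside $Y$. This fixes the ports and the links. The ports are attached to the $dk$ half-edges of $Y$ by a uniform injection.

Given $q\le k/2$ disjoint pairs of ports, the probability that each pair lands on a single vertex is at most $[(d-1)/(dk-2q)]^q\le k^{-q}$. Therefore
$$\mathbb P\{\text{at least }q\text{ vertices of }Y\text{ receive a linked pair}\}\le\frac{(C/\delta^2)^q}{q!}.\tag{11}$$

*Loopy vertices produce links.* The entries of $S^y$ and $S^{\{x,y\}}$ are Lipschitz functions of the block of $G$ on $B(y)$, uniformly in $z$. To see this, let $X=\{y\}$ or $\{x,y\}$, and let $B$ consist of $X$ and its neighbors. Cutting the edges at $X$ and adding $-i$ on all of $B$ is a perturbation $P$ with $\operatorname{Im}P=-1_B$ and $\|P\|\le C$.

The perturbed block is $R=(G_B^{-1}+P)^{-1}$, and $\|R\|\le1$. For two initial blocks $G_1,G_2$,
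$$R_1-R_2=(1-R_1P)(G_1-G_2)(1-PR_2).$$
This remains valid when the initial system already has leads elsewhere.

Now fix a sample with at least $\delta N$ loopy vertices, and take $y$ uniformly in $Y$. Cutting out $Y\setminus\{y\}$ and attaching leads has rank at most $(d+1)k$. It therefore changes $G$ by a matrix $D$ of trace norm at most $2(d+1)k/\operatorname{Im}z$. The singular value decomposition and Cauchy–Schwarz give
$$\sum_y\|D_{B(y)}\|\le C\|D\|_{\rm tr}.$$
Given $Y\setminus\{y\}$, the vertex $y$ is uniform among at least $N/2$ sites. So $\mathbb E\|D_{B(y)}\|\le Ck/s$.

The probability that $y$ is within distance three of $Y\setminus\{y\}$ is at most $Ck/N$. For small $c_1$, it follows that, except with probability $\delta/2$, the entries of $S^y$ and $S^{\{x,y\}}$ differ by at most $\delta/4$ from the corresponding entries of $S^Y$ and $S^{Y\cup x}$.

Since $y$ is loopy with probability at least $\delta$, it receives a linked pair with probability at least $\delta/2$. Hence, with probability at least $\delta/4$ over $Y$, at least $q=\lceil\delta k/4\rceil$ vertices receive linked pairs. By (11), the probability of such samples is at most $(4/\delta)(C/\delta^2)^q/q!$. As $q$ is of order $\delta^3s$, the proposition follows. ∎

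***Finite-size flow.*** Put $z_j=E+i\eta_j$, with $\eta_j$ as in the definition of the reference field. Mark the graph with $V_x$, $g_e(z_j)$ and $G_{xx}(z_j)$, viewed as points of the Riemann sphere. Call a sample *$j$-regular* if it has the following two properties.

1. The law of the marked graph seen from a uniform vertex is within $1/j$ of the corresponding law on the tree, in a fixed metric for local weak convergence.
2. Every set of $u\in[N/j,\alpha_0N]$ vertices spans at most $u[1+C_0/\ln(N/u)]$ edges.

A sample fails to be $j$-regular with probability at most $C_je^{-c_jN}$, as we now check.

For property 1, any operator with $\operatorname{Im}\mathsf H\le0$ satisfies $(\mathsf H-z_j)^{-1}=i\int_0^\infty e^{it(z_j-\mathsf H)}dt$. Truncating the integral and expanding the exponential approximates the marks uniformly by functions of a ball of fixed radius. So it suffices to control finitely many averages of bounded local functions.

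Their means converge to the tree values, because the expected number of short cycles is bounded. Each average changes by $O(1/N)$ when two edges are switched or one potential is changed. The bounded-difference inequalities for pairings and for independent variables [18] then bound a deviation of size $\tau$ by $Ce^{-c\tau^2N}$.

For property 2, put $\alpha=u/N\le\alpha_0$. The expected number of $u$-sets spanning at least $m\ge u$ edges is zero if $2m>du$. Otherwise it is at most
$$\binom Nu\frac{(du)^{2m}}{2^mm!}\Big(\frac2{dN}\Big)^m\le(e^2d)^u\,\alpha^{(m-u)/2}.$$
This is at most $e^{-u}$ when $m-u\ge C_0u/\ln(1/\alpha)$. Summing over $u\ge N/j$ proves the estimate.

Call a sample *$j$-quiet at $z$* if fewer than $N/j$ vertices are $(1/j)$-loopy there. Define
$$\mathcal D(z)=\frac1{dN}\sum_e\min\{1,\operatorname{dist}(g_e(z),g_e(z_j))\}.$$

**Proposition 3.** *Given $\varepsilon>0$, the following holds for all large $j$. Suppose that a sample is $j$-regular and $j$-quiet at $z$, where $|z-E|\le2\eta_j$, and that $\mathcal D(z)\le r/2$. Then $\mathcal D(z)\le\varepsilon$, and (2) holds with $z_0=z_j$.*

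*Proof.* Suppose there are counterexamples along a sequence $j\to\infty$. Add $g_e(z)$ and $G_{xx}(z)$ to the marks. All marks lie in compact spaces, so a subsequence converges locally to an invariant field on the tree. Write $\Gamma$ and $\tilde\Gamma$ for the limits of $g(z_j)$ and $g(z)$. By property 1, $(V,\Gamma)$ is the reference field. We show that the limit is admissible.

For (B), approximate $U$ in probability by a local rule whose discontinuities have probability zero. Apply that rule to the finite samples and use property 2.

For (A), the Schur complement formula at $e=(x\to y)$ reads
$$1/g_e=V_y-z-\mathbf 1^TM\mathbf 1,\qquad M=-i+2i(1+S)^{-1}.$$
Here $S$ is the block of $S^{\{x,y\}}$ on the $K$ ports of $y$. Quietness forces $S$ to converge to the diagonal matrix with entries $(i-\tilde\Gamma_f)/(i+\tilde\Gamma_f)$.

If no $\tilde\Gamma_f$ is infinite, this gives (1). If exactly one is infinite, then $\det(1+S)\to0$, while $\mathbf 1^T\operatorname{adj}(1+S)\mathbf 1$ has a nonzero limit. In that case $\tilde\Gamma_e=0$, again in agreement with (1).

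The function $\min(1,\operatorname{dist})$ extends continuously when one argument is in $\mathbb H$ and the other reaches the boundary. Also, $\gamma>1$ implies $\operatorname{dist}>1/2$. Thus $\mathbb P\{\gamma_e>1\}\le r$, and Proposition 1 gives $\tilde\Gamma=\Gamma$. Therefore $\mathcal D(z)\to0$.

The same Schur formula with $S^y$ shows that $G_{yy}(z)$ converges to $\mathcal G_y$. So does $G_{yy}(z_j)$, by property 1. The left side of (2) then tends to zero as well, a contradiction. ∎

*Proof of Theorem 1.* Assume $\varepsilon\le r/4$. Fix a large $j$ and put $\eta_0=\eta_j$. Join $z_0$ to $z$ by moving first horizontally and then vertically, in steps of hyperbolic length at most $r/4$.

We can do this with $O(1/r)$ points in each range $e^ns\le N\operatorname{Im}z'<e^{n+1}s$. By Proposition 2, the sample is $j$-regular and $j$-quiet at all these points, except with probability
$$Ce^{-cN}+C\sum_{n\ge0}\exp(-c\,e^ns\ln s)\le e^{-c'\Omega}.$$
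The last inequality holds for large $s_0$.

By the Schwarz–Pick lemma, $\mathcal D$ changes by at most $r/4$ in one step. It starts at $\mathcal D(z_0)=0$. If $\mathcal D\le r/4$ at one point, then $\mathcal D\le r/2$ at the next, and Proposition 3 improves this to $\mathcal D\le\varepsilon\le r/4$. Induction gives (2). The statement on the empirical law follows from property 1 and the definition of the reference field, with $\mathcal G=\mathcal G_o$.

Finally, let $N\to\infty$ at fixed $z$. Eq. (2) becomes
$$\mathbb E\min\{1,|G_{oo}(z)-G_{oo}(z_0)|\}\le\varepsilon$$
on the tree, for all $z$ with $|\operatorname{Re}z-E|\le\eta_0$ and $0<\operatorname{Im}z\le\eta_0$. So $G_{oo}(z)$ is Cauchy in probability as $z\to E$, and its limit has the law of $\mathcal G_o$.

For small $\varepsilon$, the same bound prevents $\operatorname{Im}G_{oo}(E'+i\eta)$ from tending to zero when $E'$ is near $E$. Now $\operatorname{Im}G_{oo}=|G_{oo}|^2(\eta+\sum_f\operatorname{Im}\Gamma_f)$, and $|G_{oo}|$ is tight. Hence these energies are metallic. ∎

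***Summary and discussion.*** At every delocalized energy, the local density of states on RRG stays essentially unchanged from a small macroscopic scale down to a fixed multiple of the level spacing. The samples for which this fails at scale $s/N$ have probability at most $\exp[-c\min(s\ln s,N)]$. This excludes both Poisson statistics and fractal states of the kind discussed in Ref. [5], up to the transition, and it bounds how rarely they can be imitated. We close with four comments.

(i) Several tools come from earlier work. The hyperbolic comparison is from Ref. [14], the stationary weights from Ref. [9], and the use of compactness for stability on trees from Ref. [15]. Resampling edges and descending in $\operatorname{Im}z$ follow Ref. [11]. Transferring properties of RRG to invariant fields follows Ref. [17]. What we add is Proposition 1, which needs no independence for the competing solution, and the estimate of Proposition 2.

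(ii) We do not prove convergence to GOE statistics. We also do not bound the untruncated ensemble-averaged IPR, which is sensitive to the small weight left out in (7).

(iii) The order $N$ for gaps wider than $1/\ln N$ is optimal, but $s\ln s$ for narrower gaps probably is not. The GOE value is of order $s^2$ [19]. In our proof this loss occurs only in Proposition 2.

(iv) The constants come from compactness and are not explicit. It is natural to expect that the cost per site of an infinitesimal gap vanishes at the transition roughly as $1/N_c$. This would give the correlation volume of Ref. [5] a large-deviation meaning, but we have not proved it.
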